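\documentclass[a4paper,10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}

\title{Conformal completion of Riemannian manifolds\\
with Ricci curvature bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dimensions three and four, we make a metric with Ricci curvature bounded
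from below complete by a conformal change in a collar of prescribed width.
The new lower Ricci bound depends only on the old one and on the width.
No assumption is made on volume or sectional curvature. As a consequence,
compact regions extend to closed manifolds of the same dimension with a
uniform lower Ricci bound. In every dimension $n\ge5$ we show that such a
conformal completion does not exist in general.
\end{abstract}

\tableofcontents

\section{Introduction}

Many theorems on lower Ricci bounds are proved for complete or closed
manifolds, and one would like to apply them to a single ball. This leads to
an extension problem: given a region on which $\Ric\ge-\kappa$, can one keep
the metric on an inner part and modify it further out, so as to obtain a
complete manifold of the same dimension whose Ricci curvature is bounded from
below by a \emph{uniform} constant?

Under stronger hypotheses the answer is known. When the sectional curvature
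and the injectivity radius are controlled, a conformal factor which blows up
at the boundary does the job; see Hochard \cite[\S6.1]{Ho}. This is a basic
step in the local theory of the Ricci flow \cite{Ho,ST,Lai}. When the complex
sectional curvature is non-negative, Cabezas-Rivas and Wilking \cite{CW}
approximate an open manifold by closed ones, using doubles of convex sets.

With a Ricci bound alone, one has the cut-off functions of Cheeger and Colding
\cite{CC}, whose Laplacian is bounded. They suffice for the time changes of
Han and Sturm \cite{HS}, but these produce a weighted space and increase the
dimension parameter. The Ricci tensor of a conformal metric involves the full
Hessian of the conformal factor, which a Ricci bound does not control. Complete
conformal metrics of negative Ricci curvature were constructed by Guan
\cite{Gu} and by Gursky, Streets and Warren \cite{GSW}, but they are not
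required to agree with the given metric anywhere. As far as we know, the
extension problem was open in every dimension $n\ge3$, even for non-collapsed
metrics. We solve it in dimensions three and four.

\bigskip

Manifolds are connected and without boundary, and need not be complete. For
$K\subset M$ we write $K^\rho=\{x\mid d(x,K)<\rho\}$. Given $\kappa\ge0$ and
$\rho>0$, consider the conditions
\[
(\mathcal H)\qquad K\text{ is compact},\qquad
K^\rho\text{ is relatively compact in }M,\qquad
\Ric_g\ge-\kappa\text{ on }K^\rho .
\]

\begin{theorem}\label{main}
There is a universal constant $C_0$ with the following property. Let
$n\in\{3,4\}$, let $K\subset(M^n,g)$ satisfy $(\mathcal H)$, and put
\[
\kappa'=\kappa+C_0\Big(\frac1{\rho^2}+\frac{\sqrt\kappa}{\rho}\Big).
\]
\begin{itemize}
\item[(a)] There are an open set $K\subset U\subset K^\rho$ and a smooth
function $u\ge0$ on $U$, which vanishes near $K$ and tends to $+\infty$ at
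$\partial U$, such that $e^{2u}g$ is complete on $U$ and has
$\Ric\ge-\kappa'$.
\item[(b)] A neighbourhood of $K$ is isometric to an open subset of a closed
Riemannian $n$-manifold with $\Ric\ge-\kappa'$.
\end{itemize}
\end{theorem}

Since $\kappa'\to\kappa$ as $\rho\to\infty$, a complete manifold can be
approximated by closed ones with an arbitrarily small loss. The construction
also preserves non-collapsing.

\begin{theorem}\label{approx}
Let $(M^n,g,p)$ be complete, with $n\in\{3,4\}$ and $\Ric\ge-\kappa$. There
are closed $n$-manifolds $N_i$ with $\Ric\ge-\kappa-\epsilon_i$,
$\epsilon_i\to0$, such that $B(p,i)$ is isometric to an open subset of $N_i$.
If all unit balls of $M$ have volume at least $v_0>0$, one can arrange that
all unit balls of all the $N_i$ have volume at least $v_1(\kappa,v_0)>0$.
\end{theorem}

For non-collapsed three-manifolds, the lack of an approximation of this kind
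is pointed out in \cite[\S2]{Ho}, where it prevents a direct use of Simon's
Ricci flow estimates \cite{Si}. Another consequence is that, in these
dimensions, limits of incomplete balls, such as those studied in \cite{ST},
are locally no more general than limits of closed manifolds.

\begin{corollary}\label{local}
Let $(M_i^n,p_i)$, $n\in\{3,4\}$, be such that $B(p_i,3)$ is relatively
compact and has $\Ric\ge-\kappa$. There are closed $n$-manifolds $(N_i,q_i)$
with $\Ric\ge-\kappa-C_0(1+\sqrt\kappa)$ such that $B(p_i,1)$ and $B(q_i,1)$
are isometric as metric measure spaces. In particular every
Gromov--Hausdorff limit of the balls $B(p_i,1)$ is a limit of unit balls in
closed $n$-manifolds with a uniform lower Ricci bound.
\end{corollary}

The restriction on the dimension in Theorem \ref{main}(a) is necessary, even
if the Ricci curvature is small in absolute value.

\begin{theorem}\label{counter}
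Let $n\ge5$ and $L\ge1$. There is a complete non-compact manifold $(M^n,g)$
with $|\Ric|\le1/L$ and the following property. If $U$ is open,
$p\in U\subset B(p,L)$, and $u\in C^2(U)$ is such that $u(p)=0$ and $e^{2u}g$
has $\Ric\ge-L$, then
\[
\liminf_{x\to\partial U}u(x)\le 1/L .
\]
\end{theorem}

The conformal problem is thus decided in all dimensions $n\ge3$. Theorem
\ref{counter} says nothing about other modifications of the metric, and we do
not know the answer to the following.

\begin{question}
Does Theorem \ref{main}(b) hold for $n\ge5$, with some
$\kappa'=\kappa'(n,\kappa,\rho)$?
\end{question}

\section{The main construction: a change of scale across a collar}

Both parts of Theorem \ref{main} come from one construction. It passes from
$g$ to an arbitrarily large constant multiple of $g$, at a cost in curvature
which does not depend on the multiple. Once the scale is large enough, the
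curvature of any fixed metric on the outer part is negligible. Put
\[
r_0=\min(\rho/8,\kappa^{-1/2}).
\]

\begin{theorem}[Change of scale]\label{scale}
Let $n\in\{3,4\}$ and assume $(\mathcal H)$. For every $\Lambda>0$ there is a
smooth function $u:M\to[0,\Lambda]$ such that
\begin{itemize}
\item[(i)] $u=0$ near $K$, and $u=\Lambda$ on a neighbourhood of
$M\setminus K^\rho$;
\item[(ii)] $e^{2u}g$ has $\Ric\ge-\kappa'$ on $K^\rho$;
\item[(iii)] $|u(x)-u(y)|\le1$ whenever $d_g(x,y)\le\frac12r_0e^{-u(x)}$.
\end{itemize}
\end{theorem}

Recall \cite[1.159]{Be} that
\begin{equation}\label{conf}
\Ric_{e^{2u}g}=\Ric_g-(n-2)(\nabla^2u-du\otimes du)
-\big(\Delta u+(n-2)|\nabla u|^2\big)g .
\end{equation}
For a symmetric two-tensor $H$ define
\[
P(H)=\tr H+(n-2)\lambda_{\max}(H).
\]
Then \eqref{conf} gives
\begin{equation}\label{conflow}
\Ric_{e^{2u}g}\ge\Ric_g-\big(P(\nabla^2u)+(n-2)|\nabla u|^2\big)g .
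\end{equation}
So only a one-sided bound on the Hessian is needed. It is provided by the
following cut-off functions.

\begin{proposition}\label{cutoff}
There is a universal constant $A$ with the following property. Let
$n\in\{3,4\}$ and let $K\subset M^n$ be compact. Suppose that $K^r$ is
relatively compact and that $\Ric\ge-r^{-2}$ on $K^r$. Then there is a smooth
function $v:M\to[0,1]$, equal to $0$ near $K$ and to $1$ on a neighbourhood
of $M\setminus K^r$, such that
\[
P(\nabla^2v)+\tfrac12|\nabla v|^2\le Ar^{-2}.
\]
\end{proposition}

\begin{remark}
The term $\rho^{-2}$ in $\kappa'$ cannot be removed from Theorem \ref{scale}.
Take $K=\{0\}\subset\R^n$ and $\Lambda\ge1$. The function
$u-|x|^2/(2\rho^2)$ has an interior minimum in $B(0,\rho)$, where
$u\le\frac12$ and $\nabla^2u\ge\rho^{-2}g$. By \eqref{conf}, the metric
$e^{2u}g$ has $\Ric\le-\rho^{-2}$ at that point.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{scale}}

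To obtain $v$ we solve
\begin{equation}\label{pde}
P(\nabla^2z)=(2n-2)\,a\sqrt z
\end{equation}
on a neighbourhood of $K$, with boundary value $1$. Equations with sublinear
absorption are known to produce a \emph{dead core}, an open set on which the
solution vanishes identically; see for instance \cite{AP}. We have to show
that the dead core contains $K$ as soon as $a$ exceeds a universal multiple
of $r^{-2}$. The usual barrier argument requires a Hessian comparison theorem,
so we argue by integration instead.

For $n\le4$, equation \eqref{pde} bounds $(\Delta z)^2-|\nabla^2z|^2$ from
above. By Bochner's formula this expression is a divergence up to a Ricci
term. This is the mechanism behind the estimates of Cordes \cite{Co} and
Talenti \cite{Ta}, and the algebra is that relating $\sigma_2$ to the Ricci
tensor in \cite{GVW}. Dimension four is the borderline case, in which the
argument gives no $L^2$ bound on the Hessian. With a concave weight it gives
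instead an $L^4$ bound on $\nabla z$, in the spirit of the gradient estimates
for $k$-convex functions in \cite{TW}.

Because $z$ satisfies the maximum principle, a large value of $z$ is attained
on every sphere around the given point. This costs a definite amount of $L^4$
energy, by a chaining argument like that of \cite{HK}. We obtain a pointwise
bound, and its iteration over shrinking scales yields the dead core.

Finally we add up such cut-off functions on successive layers around $K$.
Each layer enlarges the metric by a fixed factor, so the next one may be
thinner by the same factor, and the widths are summable. A similar summation,
over a geometric sequence of times, is used in \cite{Ho}.

\bigskip

Sections \ref{s:int} to \ref{s:cut} contain the proof of Proposition
\ref{cutoff}. In Section \ref{s:main} we prove Theorem \ref{scale} and its
consequences. Section \ref{s:five}, which is independent of the others, is
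devoted to Theorem \ref{counter}. The classical results that we use are
stated in the two appendices.

\section{An integral estimate}\label{s:int}

Until the end of Section \ref{s:main}, $n\in\{3,4\}$, and $C$ denotes a
universal constant which may change from line to line.

\subsection{The algebraic inequality}

\begin{lemma}\label{algebra}
Suppose that $P(H)=(2n-2)b$ with $b\ge0$, and put $m=nb-\tr H$. Then $m\ge0$,
$|H|\le C(m+b)$, and
\begin{equation}\label{alg}
(\tr H)^2-|H|^2\le2(n-1)\,b\tr H-n(n-1)\,b^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $B=bg-H$ and $\mu=-\lambda_{\min}(B)$. The hypothesis says that
$m=\tr B=(n-2)\mu$. As $\tr B\ge-n\mu$, we have $\mu\ge0$. All eigenvalues of
$B$ lie in $[-\mu,(2n-3)\mu]$, which gives the bound on $|H|$.

One eigenvalue of $B$ is $-\mu$ and the other $n-1$ have sum $(n-1)\mu$. Hence
\[
|B|^2\ge n\mu^2\ge(n-2)^2\mu^2=(\tr B)^2 ,
\]
where the second inequality uses $n\le4$. Expanding $(\tr B)^2\le|B|^2$ gives
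\eqref{alg}.
\end{proof}

\subsection{Integration by parts}

\begin{proposition}\label{integral}
Suppose that $B(x_0,10)$ is relatively compact and has $\Ric\ge-1$. Let
$z:B(x_0,10)\to[0,1]$ be a $C^2$ solution of \eqref{pde} with $a\ge1$. Then
\[
\int_{B(x_0,3)}\big(|\nabla z|^4+a^2z^{3/2}\big)\le Ca^{-2}\vol B(x_0,1).
\]
\end{proposition}

\begin{proof}
Write $H=\nabla^2z$, $b=a\sqrt z$ and $m=nb-\Delta z$, so that Lemma
\ref{algebra} applies at every point. Let $\eta$ be a $1$-Lipschitz function
with values in $[0,1]$, equal to $1$ on $B(x_0,3)$ and to $0$ outside
$B(x_0,4)$. For $0<\epsilon<1$ put
\[
\zeta=\eta^8,\qquad y=z+\epsilon,\qquad
\phi=\phi(z)=\sqrt{z+\epsilon}-\sqrt\epsilon .
\]
Primes denote derivatives in $z$. We have
\[
0\le\phi\le y^{1/2},\qquad \phi'=\tfrac12y^{-1/2},\qquad
\phi''=-\tfrac14y^{-3/2},\qquad \phi\ge z\phi' .
\]

\medskip\noindent\textbf{(i) An identity.}
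Let $W=\Delta z\,\nabla z-H(\nabla z)$. Bochner's formula reads
\[
\dv W=(\Delta z)^2-|H|^2-\Ric(\nabla z,\nabla z).
\]
Its weak form contains only two derivatives of $z$, so by approximation it
holds for $C^2$ functions. We test it against $\zeta\phi$. The term
$\int\zeta\phi'H(\nabla z,\nabla z)$ which arises is eliminated by means of
\[
0=\int\dv\big(\zeta\phi'|\nabla z|^2\nabla z\big)
=\int\Big(2\zeta\phi'H(\nabla z,\nabla z)+\zeta\phi'|\nabla z|^2\Delta z
+\zeta\phi''|\nabla z|^4+\phi'|\nabla z|^2\langle\nabla\zeta,\nabla z\rangle\Big).
\]
The result is
\begin{equation}\label{ident}
\begin{split}
\int\zeta\phi\big((\Delta z)^2-|H|^2\big)
={}&\int\zeta\phi\Ric(\nabla z,\nabla z)
-\frac32\int\zeta\phi'|\nabla z|^2\Delta z
-\frac12\int\zeta\phi''|\nabla z|^4\\
&-\frac12\int\phi'|\nabla z|^2\langle\nabla\zeta,\nabla z\rangle
-\int\phi\langle W,\nabla\zeta\rangle .
\end{split}
\end{equation}

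\medskip\noindent\textbf{(ii) Use of the equation.}
Since $\phi(0)=0$, the product $\phi b$ is a $C^1$ function of $z\in[0,1]$.
By \eqref{alg} and an integration by parts, the left side of \eqref{ident} is
at most
\[
-2(n-1)\int\zeta(\phi b)'|\nabla z|^2
-2(n-1)\int\phi b\langle\nabla\zeta,\nabla z\rangle
-n(n-1)\int\zeta\phi b^2 .
\]
On the right side of \eqref{ident} we substitute $\Delta z=nb-m$. From
$\phi\ge z\phi'$ we get $(\phi b)'\ge\frac32\phi'b$, hence
\[
2(n-1)(\phi b)'-\tfrac{3n}2\phi'b\ge0 ,
\]
and the corresponding term can be dropped. Put
$\Gamma=\eta^8y^{-3/2}|\nabla z|^4$. Using $\Ric\ge-1$ and
$|W|\le C(m+b)|\nabla z|$, we arrive at
\begin{equation}\label{step2}
\begin{split}
\int\Big(\Gamma+\eta^8y^{-1/2}m|\nabla z|^2+\eta^8\phi b^2\Big)
\le C\int\Big(&\eta^8y^{1/2}|\nabla z|^2+\eta^7y^{-1/2}|\nabla z|^3\\
&+\eta^7y^{1/2}m|\nabla z|+a\eta^7y|\nabla z|\Big).
\end{split}
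\end{equation}

\medskip\noindent\textbf{(iii) Absorption.}
As $m\ge0$, for every $\delta>0$ we have
\[
\eta^7y^{1/2}m|\nabla z|\le\delta\,\eta^8y^{-1/2}m|\nabla z|^2
+\delta^{-1}\eta^6y^{3/2}m .
\]
For a small universal $\delta$, the first term is absorbed by the left side
of \eqref{step2}. In the second we use $m=nb-\Delta z$ and integrate by parts:
\[
\int\eta^6y^{3/2}m\le C\int\Big(a\eta^6y^2+\eta^6y^{1/2}|\nabla z|^2
+\eta^5y^{3/2}|\nabla z|\Big).
\]
With $X=\eta^4y^{5/2}$, the remaining terms which contain $\nabla z$ are
\begin{align*}
\eta^8y^{1/2}|\nabla z|^2\le\eta^6y^{1/2}|\nabla z|^2&=\Gamma^{1/2}X^{1/2},&
\eta^7y^{-1/2}|\nabla z|^3&=\Gamma^{3/4}X^{1/4},\\
\eta^5y^{3/2}|\nabla z|&=\Gamma^{1/4}X^{3/4},&
a\eta^7y|\nabla z|&=\Gamma^{1/4}\big(a^{4/3}\eta^{20/3}y^{11/6}\big)^{3/4}.
\end{align*}
We apply Young's inequality to each and absorb the multiples of $\Gamma$.
Since $y\le2$, we have $\eta^8|\nabla z|^4\le C\Gamma$. Letting
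$\epsilon\to0$ therefore gives
\begin{equation}\label{step3}
\int\eta^8\big(|\nabla z|^4+a^2z^{3/2}\big)
\le C\int\Big(\eta^4z^{5/2}+a\eta^6z^2+a^{4/3}\eta^{20/3}z^{11/6}\Big).
\end{equation}

\medskip\noindent\textbf{(iv) Conclusion.}
Where $\eta>0$, set $t=a^{-2}\eta^{-4}$. Because $z\le1$, the integrand on the
right of \eqref{step3} is at most
\[
a^2\eta^8z^{3/2}\big(t+t^{1/2}+t^{1/3}\big).
\]
On the set where $t$ is less than a small universal constant, this is absorbed
by the left side. On the complementary set we use $a^2\eta^8=a^{-2}t^{-2}$,
which shows that the integrand is at most $Ca^{-2}$. Finally
$\vol B(x_0,4)\le C\vol B(x_0,1)$ by \eqref{BG}.
\end{proof}

\section{A pointwise lemma}\label{s:pt}

\begin{lemma}\label{pointwise}
Under the assumptions of Proposition \ref{integral}, $z(x_0)\le Ca^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume $z(x_0)>0$. At a local maximum $P(\nabla^2z)\le0$, so by
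\eqref{pde} the function $z$ has no positive local maximum. Hence for every
$t\in(0,1)$ there is a point $x_t$ with $d(x_0,x_t)=t$ and
$z(x_t)\ge z(x_0)$.

Let $V=\vol B(x_0,1)$ and $s_j=2^{-j}$, and write $z_B$ for the mean of $z$
on a ball $B$. We sum the differences of the means on the balls
$B(x_t,s_j)$. By \eqref{BG}, \eqref{Poin} and H\"older's inequality,
\[
z(x_t)\le z_{B(x_t,1)}+C\sum_{j\ge0}s_j
\bigg(\frac1{\vol B(x_t,2s_j)}\int_{B(x_t,2s_j)}|\nabla z|^4\bigg)^{1/4}.
\]
Since $n\le4$, \eqref{BG} gives $\vol B(x_t,2s_j)\ge C^{-1}s_j^4V$. Moreover
$B(x_t,2s_j)$ is contained in the shell
\[
S_j(t)=\{x\in B(x_0,3)\mid |d(x_0,x)-t|<2s_j\}.
\]
Thus, for every $t\in(0,1)$,
\[
z(x_0)\le\frac CV\int_{B(x_0,3)}z
+C\sum_{j\ge0}\bigg(\frac1V\int_{S_j(t)}|\nabla z|^4\bigg)^{1/4}.
\]
A given point belongs to $S_j(t)$ for a set of $t$ of length at most $4s_j$.
Integrating over $t\in(0,1)$ and using Jensen's inequality, we find
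\[
z(x_0)\le C\bigg(\frac1V\int_{B(x_0,3)}z^{3/2}\bigg)^{2/3}
+C\bigg(\frac1V\int_{B(x_0,3)}|\nabla z|^4\bigg)^{1/4}\sum_{j\ge0}s_j^{1/4}.
\]
By Proposition \ref{integral} the right side is at most
$C(a^{-8/3}+a^{-1/2})$.
\end{proof}

We shall use the lemma in the following scale-invariant form.

\begin{corollary}\label{reform}
There is a universal constant $a_0$ with the following property. Suppose that
$B(x,10\ell)$ is relatively compact and has $\Ric\ge-\ell^{-2}$. Let $z$ be a
$C^2$ solution of \eqref{pde} on this ball with $0\le z\le s$. If
$a\ell^2\ge a_0\sqrt s$, then $z(x)\le s/16$.
\end{corollary}

\begin{proof}
For the metric $\ell^{-2}g$, the function $z/s$ solves \eqref{pde} with
$a\ell^2/\sqrt s$ in place of $a$.
\end{proof}

\section{Proof of Proposition \ref{cutoff}}\label{s:cut}

By scaling we may assume $r=1$. Choose a smooth compact domain $\Omega$, not
necessarily connected, with $K^{1/2}\subset\Omega\subset K^1$. If $\Omega=M$
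we take $v=0$. Otherwise every component of $\Omega$ has non-empty boundary.
Put $a=10^4a_0$.

\medskip\noindent\textbf{(i) Solving the equation.}
For $w\in C^1(\Omega)$, let $Tw$ be the solution given by Theorem
\ref{bellman} of
\[
P(\nabla^2z)=(2n-2)a\sqrt{w_+}\ \text{ in }\Omega,\qquad
z=1\ \text{ on }\partial\Omega .
\]
The $C^{1/2}$ norm of $\sqrt{w_+}$ is bounded by a multiple of
$\|w\|_{C^1}^{1/2}$. Hence
\[
\|Tw\|_{C^{2,\alpha}}\le C_{\Omega,g}\big(1+\|w\|_{C^1}^{1/2}\big).
\]
So $T$ maps a large closed ball of $C^1(\Omega)$ into a compact subset of that
ball. It is continuous, by this bound and the uniqueness of solutions.
Schauder's theorem provides a fixed point $z\in C^{2,\alpha}(\Omega)$.

We have $P(\nabla^2z)\ge0$ everywhere, and $P(\nabla^2z)=0$ on $\{z<0\}$. The
maximum principle gives $0\le z\le1$, so $z$ solves \eqref{pde}. The constants
in this step depend on $(\Omega,g)$, but they will not be used again.

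\medskip\noindent\textbf{(ii) The dead core.}
Define
\[
\ell_j=\frac{2^{-j}}{100},\qquad s_j=16^{-j},\qquad
d_0=\frac12,\qquad d_{j+1}=d_j-10\ell_j .
\]
Then $a\ell_j^2=a_0\sqrt{s_j}$ and $d_j>\frac3{10}$ for all $j$. We know that
$z\le s_0$ on $K^{d_0}$. Suppose that $z\le s_j$ on $K^{d_j}$. For
$x\in K^{d_{j+1}}$ the ball $B(x,10\ell_j)$ lies in $K^{d_j}$, and Corollary
\ref{reform} gives $z(x)\le s_{j+1}$. By induction, $z=0$ on $K^{3/10}$.

\medskip\noindent\textbf{(iii) Truncation and smoothing.}
The operator $P$ is positively homogeneous, and for every covector $\xi$
\begin{equation}\label{rankone}
P(H-\xi\otimes\xi)\le P(H)-|\xi|^2 .
\end{equation}
Let $\chi:[0,1]\to[0,1]$ be smooth and concave, with $\chi(0)=0$,
$0\le\chi'\le2$, and $\chi=1$ on $[\frac23,1]$. The function $f=\chi(z)$,
extended by $1$ outside $\Omega$, is $C^2$ on $M$ and satisfies
\[
P(\nabla^2f)\le2(2n-2)a\le12a .
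\]
For $\bar v=\log(1+f)$ we have
$\nabla^2\bar v=(1+f)^{-1}\nabla^2f-d\bar v\otimes d\bar v$. By
\eqref{rankone},
\[
P(\nabla^2\bar v)+|\nabla\bar v|^2\le12a .
\]
Since $\log2>\frac12$, the function $v=\bar v/\log2$ has all the required
properties with $A=24a$, except that it is only $C^2$.

Mollify $v$ in finitely many charts and combine the results with a partition
of unity. This gives smooth functions with values in $[0,1]$, equal to $0$
near $K$ and to $1$ near $M\setminus K^1$, which converge to $v$ in $C^2$.
One of them satisfies the inequality with $A=24a+1$. \qed

\section{Construction of the conformal factor}\label{s:main}

\begin{proof}[Proof of Theorem \ref{scale}]
Write $d_K=d(\cdot,K)$, and put
\[
h=\frac{2r_0}\rho\le\frac14,\qquad r_j=r_0e^{-jh},\qquad
t_j=\sum_{i<j}r_i .
\]
The numbers $t_j$ increase to $t_\infty=r_0/(1-e^{-h})<\rho$. Since
$\kappa\le r_j^{-2}$, Proposition \ref{cutoff} applies to the compact set
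$\{d_K\le t_j\}$ with radius $r_j$. It gives a function $v_j$ which vanishes
near $\{d_K\le t_j\}$ and equals $1$ near $\{d_K\ge t_{j+1}\}$. Define
\begin{equation}\label{defu}
u=\sum_{j\ge0}h_jv_j,\qquad h_j=\min\big(h,(\Lambda-jh)_+\big).
\end{equation}
The sum is finite, and (i) holds.

Let $J$ be the first index with $Jh\ge\Lambda$. Consider the layers
\[
A_j=\{t_j\le d_K<t_{j+1}\}\quad(j<J),\qquad A_J=\{d_K\ge t_J\}.
\]
Near $A_J$ we have $u=\Lambda$, and there (ii) is clear. Near $A_j$, for
$j<J$, we have $u=jh+h_jv_j$. As $(n-2)h_j\le\frac12$,
\[
P(\nabla^2u)+(n-2)|\nabla u|^2
\le h_j\big(P(\nabla^2v_j)+\tfrac12|\nabla v_j|^2\big)
\le\frac{Ah}{r_0^2}\,e^{2jh}\le\frac{Ah}{r_0^2}\,e^{2u}
\]
on $A_j$. By \eqref{conflow} and $u\ge0$, the metric $e^{2u}g$ has Ricci
curvature at least $-\kappa-Ah/r_0^2$ there. Moreover
\[
\frac{Ah}{r_0^2}=\frac{2A}{\rho r_0}
\le2A\Big(\frac8{\rho^2}+\frac{\sqrt\kappa}\rho\Big).
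\]
This proves (ii) with $C_0=16A$.

For (iii), let $x\in A_j$ with $j\le J$. Then $u(x)\ge(j-1)h$, so
\[
\tfrac12r_0e^{-u(x)}\le\tfrac12e^{2h}r_{j+1}<r_{j+1}.
\]
A point $y$ as in (iii) therefore lies in $A_j$ or in an adjacent layer, and
$|u(x)-u(y)|\le2h\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Take $h_j=h$ for all $j$ in \eqref{defu}. The sum is locally finite on
$U=\{d_K<t_\infty\}$ and tends to $+\infty$ at $\partial U$. The curvature
estimate on each layer is unchanged. A curve which crosses the $j$-th layer
has length at least $e^{jh}r_j=r_0$ for $e^{2u}g$. Since the sets
$\{d_K\le t_j\}$ are compact and exhaust $U$, this metric is complete.

(b) Choose a smooth compact connected domain $\Omega\subset M$ whose interior
contains the closure of $K^\rho$. Let $N$ be any closed $n$-manifold containing
$\Omega$, for example its double. Extend $g|_\Omega$ to a smooth metric
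$\hat g$ on $N$. The $\rho$-neighbourhood of $K$ in $(N,\hat g)$ is still
$K^\rho$, so Theorem \ref{scale} applies on $N$.

Outside $K^\rho$ the resulting metric is $e^{2\Lambda}\hat g$. As $N$ is
compact and $\hat g$ does not depend on $\Lambda$, the Ricci curvature there is
at least $-\kappa'$ once $\Lambda$ is large. On $K^\rho$ the same bound holds
for every $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Apply the preceding construction with $K=\overline{B(p,i)}$ and $\rho=i+8$,
choosing $\Omega$ so that it contains $K^{\rho+1}$. This gives the first
assertion.

For the second, let $s=\min(1,\kappa^{-1/2})$, so that $s\le r_0$. For
$x\in N$ put $t=\frac12se^{-u(x)-1}$. We claim that, for large $\Lambda$,
\[
\vol_{\hat g}B_{\hat g}(x,t)\ge v_2t^n,\qquad v_2=v_2(\kappa,v_0)>0 .
\]
If $x\in K^\rho$, this is the Bishop--Gromov inequality in $M$. If
$x\notin K^\rho$, then $t\le e^{-\Lambda}$, and sufficiently small balls of
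the closed manifold $(N,\hat g)$ have almost Euclidean volume.

By Theorem \ref{scale}(iii), $|u-u(x)|\le1$ on $B_{\hat g}(x,t)$. This ball is
therefore contained in the unit ball of $e^{2u}\hat g$ centred at $x$. Its
volume for that metric is at least
\[
e^{n(u(x)-1)}v_2t^n=v_2\Big(\frac s{2e^2}\Big)^n. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
Apply Theorem \ref{main}(b) with $K=\overline{B(p_i,2)}$ and $\rho=1$, and let
$q_i$ be the image of $p_i$. In either manifold, a curve which joins two
points of the unit ball and leaves $K$ has length greater than $2$. Hence the
two unit balls correspond, with the same distances and the same measure.
\end{proof}

\section{Dimension five and higher}\label{s:five}

In this section $n\ge5$, and we put $k=n-2$ and $\beta=1/n$. The positive
constants $c$ and $C$ depend only on $n$. For a unit vector $e$ we write
\[
L_ef=\Delta f+k\,\nabla^2f(e,e),\qquad Qf=\min_{|e|=1}L_ef .
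\]
We shall construct almost Ricci-flat manifolds carrying a function $\psi$,
close to a $1$-Lipschitz function, for which $Q\psi$ is very negative. They are
obtained by inserting Riemannian Schwarzschild metrics into a flat manifold,
a surgery used by Anderson \cite{An}.

\subsection{A function on the Schwarzschild space}

Let $S=\R^2\times\Sph^k$ carry the complete Ricci-flat metric \cite{Tan}
\begin{equation}\label{schw}
V\,d\tau^2+V^{-1}dr^2+r^2g_{\Sph^k},\qquad V=1-r^{1-k},\quad r\ge1,\quad
\tau\in\R\big/\tfrac{4\pi}{k-1}\Z .
\end{equation}
The function $r$ is smooth on $S$. On $\{r>1\}$ let $\nu=\sqrt V\,\partial_r$.
Let $Y$ be the first coordinate function of $\Sph^k\subset\R^{k+1}$.

For a metric of the form \eqref{schw}, with any function $V(r)$, and for a
unit vector $e$ tangent to $\Sph^k$, one has
\begin{equation}\label{hess}
\nabla^2(aY)(\nu,\nu)=\big(Va''+\tfrac12V'a'\big)Y,\qquad
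\nabla^2(aY)(e,e)=\Big(\frac{Va'}r-\frac a{r^2}\Big)Y ,
\end{equation}
where $a=a(r)$. In the direction of $\partial_\tau$ the Hessian equals
$\frac12V'a'Y$. It follows that
\begin{equation}\label{LaY}
L_\nu(aY)=\Big((k+1)Va''+\big(1+\tfrac k2\big)V'a'
+k\Big(\frac{Va'}r-\frac a{r^2}\Big)\Big)Y .
\end{equation}
Similarly, since $(k+1)\beta-1=-1/n$,
\begin{equation}\label{Lr}
L_\nu r^\beta=\beta r^{\beta-2}\Big(-\frac Vn+\big(1+\tfrac k2\big)rV'\Big).
\end{equation}

\begin{lemma}\label{model}
There are a smooth function $\Psi$ on $S$ and a constant $c_1>0$ such that
\[
Q\Psi\le-c\,r^{\beta-2},\qquad \Psi=rY+c_1r^\beta+E,\qquad
|\nabla^jE|\le Cr^{-j}\quad(j=0,1,2).
\]
\end{lemma}

\begin{proof}
\textbf{(i)} Consider the linear differential equation $L_\nu(aY)=0$ given by
\eqref{LaY}. It has a regular singular point at $r=1$, with exponents $0$ and
$k/(2k+2)$. Let $a$ be the solution which is analytic at $r=1$ and has
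$a(1)=1$. The equation gives $a'(1)>0$. At a first zero of $a'$ it would give
$a''>0$, which is impossible. Thus $a'>0$ and $a\ge1$ everywhere.

Infinity is also a regular singular point. The coefficients differ from those
for $V=1$ by relative terms of order $r^{1-k}$, and there is a basis of
solutions of the form
\[
r\big(1+O(r^{1-k})\big),\qquad r^{-k/(k+1)}\big(1+O(r^{1-k})\big).
\]
Since $a\ge1$, the first one occurs in $a$ with a positive coefficient. After
multiplying $a$ by a positive constant we have $a=r+O(r^{-k/(k+1)})$, and this
expansion can be differentiated.

The function $F=aY$ is smooth on $S$, and $L_\nu F=0$ on $\{r>1\}$. At a point
where $r=1$ and $Y>0$, the first expression in \eqref{hess} is positive and
the second is negative. Hence $QF<0$ at such a point. Fix a small open ball
$D$ around it such that $QF\le-c$ on $\overline D$.

\medskip\noindent\textbf{(ii)} Choose a Morse function $\sigma$ on $S$ which
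equals $-r$ outside a compact set. Composing it with a compactly supported
diffeomorphism, we may assume that its finitely many critical points lie in
$D$. Outside $D$ we then have $|\nabla\sigma|\ge c$ and
$|\nabla^2\sigma|\le C$. For a large constant $\lambda$ and every unit vector
$e$, it follows that
\[
L_e(-e^{\lambda\sigma})
\le-e^{\lambda\sigma}\big(\lambda^2|\nabla\sigma|^2-C\lambda\big)
\le-e^{\lambda\sigma}\qquad\text{outside }D .
\]
By \eqref{Lr}, $L_\nu r^\beta\le-cr^{\beta-2}$ outside a compact set, and
$L_\nu r^\beta$ is bounded on that set. So for a small constant $\theta>0$, the
function $G=-e^{\lambda\sigma}+\theta r^\beta$ satisfies
\[
L_\nu G\le-cr^{\beta-2}\qquad\text{on }\{r>1\}\setminus D .
\]

\medskip\noindent\textbf{(iii)} Put $\Psi=F+\epsilon G$. On
$\{r>1\}\setminus D$ we have
\[
Q\Psi\le L_\nu\Psi\le-\epsilon cr^{\beta-2},
\]
and by continuity the bound on $Q\Psi$ holds on all of
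$S\setminus\overline D$. On $\overline D$ we have $Q\Psi\le-c+C\epsilon$, which
is negative for small $\epsilon$. The expansion holds with
$c_1=\epsilon\theta$ and $E=(a-r)Y-\epsilon e^{\lambda\sigma}$.
\end{proof}

\subsection{Gluing}

Fix a smooth function $\omega:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to
$0$ on $[2,\infty)$. For large $R$, replace $V$ in \eqref{schw} by
\[
V_R=1-r^{1-k}\omega(r/R).
\]
The new metric is Ricci-flat for $r\le R$ and flat for $r\ge2R$, and it
satisfies $|\Ric|\le CR^{-k-1}$ everywhere.

Start from the flat manifold $\R^{k+1}\times(\R/\frac{4\pi}{k-1}\Z)$. Around
each point $q$ of the lattice $5R\,\Z^{k+1}$, replace the region
$\{|x-q|\le2R\}$ by the region $\{r\le2R\}$ of the new metric. This gives a
complete non-compact manifold $(M_R,g_R)$.

We extend $r$ to $M_R$ as the Euclidean distance to the lattice, so that
$r\le3nR$. We extend the coordinate $x_1$ over the piece at $q$ as $q_1+rY$.
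Because $V_R\le1$, the function $x_1$ is $1$-Lipschitz. Define
\[
\psi=x_1+c_1r^\beta+\omega(2r/R)\,E .
\]

\begin{lemma}\label{barrier}
For large $R$ we have $|\psi-x_1|\le CR^\beta$. Moreover, near every point
$x\in M_R$ there is a smooth function $\psi_x\ge\psi$ with
\[
\psi_x(x)=\psi(x),\qquad Q\psi_x(x)\le-cR^{\beta-2}.
\]
\end{lemma}

\begin{proof}
The first assertion is clear. Where $r<R/2$, the function $\psi$ differs from
$\Psi$ by a constant, and Lemma \ref{model} applies.

Where $R/2\le r\le2R$, the function $\psi$ is smooth. Using \eqref{LaY} and
\eqref{Lr} with $V_R$ in place of $V$, we find
\[
L_\nu x_1=O(R^{-k}),\qquad L_\nu\big(\omega(2r/R)E\big)=O(R^{-2}),\qquad
L_\nu r^\beta\le-cR^{\beta-2}.
\]
The last term dominates for large $R$.

Where $r>2R$ the metric is flat. Let $q$ be a lattice point nearest to $x$, and
take $\psi_x=x_1+c_1|\cdot-\,q|^\beta$. The bound follows from \eqref{Lr} with
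$V=1$ and from $r\le3nR$.
\end{proof}

\subsection{Proof of Theorem \ref{counter}}

Let $\ell=R^{\beta/2-2}$. From now on we use the metric $g=\ell^2g_R$ on
$M=M_R$, and we replace $\psi$ and $\psi_x$ by $\ell\psi$ and $\ell\psi_x$.
Then
\[
|\Ric|\le CR^{3-k-\beta},\qquad Q\psi_x(x)\le-cR^{\beta/2},\qquad
|\psi(x)-\psi(y)|\le d(x,y)+C\ell R^\beta .
\]
Since $k\ge3$, we may take $R$ so large that $|\Ric|\le1/L$ and
$C\ell R^\beta\le1$.

Let $p$, $U$ and $u$ be as in the statement, and suppose that
$\liminf_{x\to\partial U}u>1/L$. Put $\delta=1/(L(L+1))$, so that
$\delta|\psi-\psi(p)|\le1/L$ on $U$. Near $\partial U$, the function
$u+\delta\psi$ exceeds its value at $p$. It therefore attains its minimum at
some point $x\in U$, and $u(x)\le1/L\le1$.

The function $u+\delta\psi_x$ also has a local minimum at $x$. Hence there is a
$g$-unit vector $e$ at $x$ such that
\[
L_eu\ge-\delta L_e\psi_x\ge c\,\delta R^{\beta/2}.
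\]
The gradient terms in \eqref{conf} contribute
$(n-2)\big(du(e)^2-|\nabla u|^2\big)\le0$ in the direction $e$. So
\[
-8L\le-L\exp(2u(x))\le\Ric_{e^{2u}g}(e,e)\le\Ric_g(e,e)-L_eu
\le1-c\,\delta R^{\beta/2}.
\]
This is a contradiction once $R$ is large in terms of $n$ and $L$ only. \qed

\appendix

\section{Classical results under a lower Ricci bound}

Suppose that $B(x_0,10)$ is relatively compact in $(M^n,g)$ and has
$\Ric\ge-1$. Let $y\in\overline{B(x_0,1)}$. The Bishop--Gromov inequality
gives, for $0<s\le2$,
\begin{equation}\label{BG}
\vol B(y,2s)\le C(n)\vol B(y,s),\qquad
\vol B(y,s)\ge C(n)^{-1}s^n\vol B(x_0,1).
\end{equation}
The segment inequality of Cheeger and Colding \cite[Theorem 2.11]{CC} gives,
for $0<s\le1$ and $f\in C^1$,
\begin{equation}\label{Poin}
\int_{B(y,s)}\big|f-f_{B(y,s)}\big|\le C(n)\,s\int_{B(y,2s)}|\nabla f| .
\end{equation}
The proofs use only minimizing geodesics contained in $B(x_0,10)$, so $M$
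need not be complete.

\section{The Dirichlet problem for $P$}

In a local orthonormal frame,
\[
P(\nabla^2z)=\max_{|e|=1}\big(\delta^{ij}+(n-2)e^ie^j\big)\nabla_i\nabla_jz .
\]
This is a maximum of linear operators with smooth coefficients, with
ellipticity constants $1$ and $n-1$, and without zeroth order term. Thus $P$ is
a uniformly elliptic Bellman operator, and it satisfies the maximum and
comparison principles. We use the classical solvability theorem for such
operators, due to Evans \cite{Ev}, Krylov \cite{Kr} and, for H\"older data,
Safonov \cite{Sa}; see also \cite[Chapter 17]{GT}.

\begin{theorem}\label{bellman}
Let $(\Omega,g)$ be a smooth compact Riemannian manifold, each component of
which has non-empty boundary. There are $\alpha\in(0,\frac12)$ and
$C_{\Omega,g}$ such that, for every $f\in C^\alpha(\Omega)$, the problem
\[
P(\nabla^2z)=f\ \text{ in }\Omega,\qquad z=1\ \text{ on }\partial\Omega
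\]
has a unique solution $z\in C^{2,\alpha}(\Omega)$, and
$\|z\|_{C^{2,\alpha}}\le C_{\Omega,g}(1+\|f\|_{C^\alpha})$.
\end{theorem}

The references treat domains of $\R^n$. Their interior and boundary estimates
are local, and apply in charts. The only global ingredient is the bound on
$\sup|z|$. It follows from the barriers $\pm e^{\lambda\sigma}$, where $\sigma$
is a function without critical points on $\Omega$ and $\lambda$ is large.

\end{document}
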